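\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{thm}[defi]{Theorem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\fEmb}{f\mathrm{Emb}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\GC}{\mathsf{GC}}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}

\title{Vassiliev classes which vanish on \\ the space of classical knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that Sinha's form of the Vassiliev spectral sequence for long knots in $\R^3$ contains a non-zero rational class which survives to the last page but is zero in the cohomology of the space of knots. The class has degree $4$ and order $6$. More generally, for every $k\geq 2$, all Vassiliev classes of degree $k$ and order at most $k+2$ vanish on the space of knots.
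\end{abstract}
\maketitle

\section{Introduction}
A \emph{Vassiliev class} is a cohomology class of a finite stage of the embedding calculus tower for the rational chains on the space of long knots, two classes being identified if they agree at a later stage (see section \ref{Spre} for the precise definition). The Vassiliev classes of degree $k$ form a vector space $\V^k$ filtered by \emph{order}, whose associated graded space is the last page of Sinha's spectral sequence \cite{S1,S2}. The second page of this spectral sequence is the first page of Vassiliev's original one \cite{V,T2}.

For knots in $\R^d$ with $d\geq 4$, the Vassiliev classes are exactly the cohomology classes of the space of knots, and formality of the little balls operads identifies them with graph cohomology \cite{LTV,LT}. For $d=3$ the spectral sequence still degenerates over $\Q$ \cite{M1,ST}, so $\V^*$ is again graph cohomology. But in this dimension the convergence theorems do not apply, and one only has an evaluation map
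\begin{equation}\label{EQev}
\V^k\longrightarrow H^k(\Emb_c(\R,\R^3);\Q)
\end{equation}
to the cohomology of the space of long knots. Since Vassiliev's work it has been a basic question whether the classes produced by the spectral sequence are really non-zero, that is, whether (\ref{EQev}) is injective. This is so for $k=0$, where the classes are the finite type invariants. The first class of degree $1$ is non-zero by Turchin \cite{T4} and Sakai \cite{Sak}. See \cite{Z,X} for recent work on other classes of degree $1$. To our knowledge, no class was known to vanish.

In this paper, we show that the answer to the question is negative.
\begin{thm}\label{Tmain1}
The map \textup{(\ref{EQev})} is not injective. There is a non-zero Vassiliev class of degree $4$ and order $6$ which is zero in $H^4(\Emb_c(\R,\R^3);\Q)$.
\end{thm}
This comes from a vanishing line which holds for classical knots and fails for graph cohomology.
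\begin{thm}\label{Tmain2}
Let $k\geq 2$. Every Vassiliev class of degree $k$ and order at most $k+2$ is zero in $H^k(\Emb_c(\R,\R^3);\Q)$.
\end{thm}
The condition $k\geq 2$ is necessary. The knot invariant of order $2$ and the class of \cite{T4} lie on the same line, with $k=0$ and $k=1$. The class of Theorem \ref{Tmain1} comes from the six-loop class in the odd graph complex found by Bar-Natan and McKay \cite{BM}. It gives a non-zero cohomology class of the space of long knots in $\R^d$ for every odd $d\geq 5$.

We outline the proof. We work with framed knots, and attach to a homology class $z$ of degree $k$ its \emph{excess} $j-k$, where $j$ is the first stage of the tower which detects $z$. Theorem \ref{Tmain2} says that the excess is at least $6$ if $k\geq 2$ (Theorem \ref{Texcess}).

In section \ref{Sspectral} we show that the excess is always even, and at least $4$ in positive degrees. Both facts depend on a differential in the spectral sequence of the framed Kontsevich operad. For odd $d\geq 5$ this is the differential which Moriya \cite{M2} found and used to prove non-formality of the framed little balls operad. We need it for $d=3$, where his convergence argument is not available.

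In section \ref{Sgeneration} we deduce from the theorems of Hatcher \cite{H} and Budney \cite{B1,B3} that the homology of the space of knots is generated from degree $0$ by splicing and by two circle actions. This step is special to dimension $3$.

In section \ref{Sproof} we estimate the effect of these operations on the excess. Only one of them can lower it, namely the Fox--Hatcher operator $B$, and it does so by at most $2$. The main point is that these losses do not accumulate. We have $B^2=0$, and a splicing placed between two applications of $B$ is the sum of a cabling, which $B$ can be moved through, and of crossing changes, each of which raises the excess by $2$.

A different failure in dimension $3$ was found by Marino and Salvatore \cite{MS}, who showed that the spectral sequence does not degenerate modulo $2$. Our result is rational, and concerns classes which survive. Non-formality of the framed little $3$-balls operad is due to Khoroshkin and Willwacher \cite{KW}. The homology of the space of knots was studied by way of splicing in \cite{BC}.

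\section{Preliminary}\label{Spre}
In this section, we fix notation and state the known results on spectral sequences and graph complexes which we use.
\begin{itemize}
\item All coefficients are in $\Q$, and $C_*$ denotes singular chains. We regard $S^1$ as a group of length $1$ with neutral element $*$. We identify $S^3$ with $\R^3\cup\{\infty\}$, and $S^1$ with the great circle which closes up the first coordinate axis, so that $*=\infty$ and $S^1-\{*\}=\R$.

\item Let $\U$ be the poset of open subsets of $S^1$ which contain $*$ and have finitely many components. For $U\neq S^1$, let $|U|$ be the number of components not containing $*$, and put $|S^1|=\infty$. Let $\U_j=\{U\in\U : |U|\leq j\}$. A \emph{presheaf} is a contravariant functor on $\U$.

\item Let $\Emb(U)$ be the space of embeddings $U\to S^3$ which have the standard position and tangent direction at $*$. Let $\fEmb(U)$ be the space of embeddings $U\to S^3$ with a unit normal vector field, modulo $SO_4$. Each orbit has a unique representative whose frame at $*$ is standard, so there is a forgetful map of presheaves $\fEmb\to\Emb$. We put
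\[
X=\fEmb(S^1).
\]
We have $\Emb(S^1)\simeq \Emb_c(\R,\R^3)$ and $X\simeq \Emb(S^1)\times\Z$, where $\Z$ records the framing number.

\item For $Y=\Emb$ or $\fEmb$, we put
\[
T_jY=\holim_{U\in\U_j}C_*(Y(U)),\qquad T_{-1}Y=0 .
\]
For $\epsilon>0$, let $\U_j^\epsilon\subset\U_j$ consist of the sets whose components all have length less than $\epsilon$. By Weiss \cite[Theorem 3.9 and section 10]{W}, the projection
\begin{equation}\label{EQsmall}
T_jY\longrightarrow \holim_{U\in\U^\epsilon_j}C_*(Y(U))
\end{equation}
is a quasi-isomorphism.

\item We put $\V^k=\colim_j H_k(T_j\Emb)^*$. The map (\ref{EQev}) is induced by the restrictions $C_*(\Emb(S^1))\to T_j\Emb$. An element of $\V^k$ has \emph{order at most $n$} if it comes from the stage $j=2n-k$.

\item For $z\in H_k(X)$ we put
\[
v(z)=\sup\{a\geq 0 : z\text{ is zero in }H_k(T_{a-1}\fEmb)\},\qquad e(z)=v(z)-k .
\]
We call $e(z)$ the \emph{excess} of $z$. It may be $\infty$.

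\item Let $\K_3$ be the Kontsevich operad, $f\K_3=\K_3\rtimes SO_3$ its framed version, and $\A$ the associative operad (see \cite[section 2]{M2}). A point $\mu\in S^2=\K_3(2)$ makes $\K_3$ and $f\K_3$ multiplicative operads, so we have cosimplicial spaces $\K_3^\bullet\subset f\K_3^\bullet$. The diagram $\fEmb|_{\U_j}$ is modelled by the $j$-th truncation of $f\K_3^\bullet$ \cite{S1,S2,Sal}. Hence $\{T_j\fEmb\}_j$ is the tower of partial totalizations of $C_*(f\K_3^\bullet)$. We obtain maps of homology spectral sequences
\[
E^r(\K_3)\longrightarrow E^r(\fEmb)\longrightarrow E^r(\Emb).
\]
We write $E^r_{j,k}$ for the part of stage (or arity) $j$ and \emph{total} degree $k$. If $z\in H_k(X)$ and $v(z)=j<\infty$, the leading term of $z$ is non-zero in $E^r_{j,k}(\fEmb)$ for all $r\geq 2$.

\item We put $HH=E^2(\K_3)$. This is the Hochschild homology of the operad $H_*(\K_3)$, and is a Gerstenhaber algebra. Let $x\in HH_{2,0}$ be the class of $[S^2]$. Its bracket $\{x,x\}\in HH_{3,1}$ is non-zero.

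\item A \emph{hairy graph} is a connected graph with at least one univalent vertex (a hair), whose other vertices, called internal, have valence at least $3$. Its \emph{order} is the number of edges minus the number of internal vertices. Its \emph{degree} is the sum of $\operatorname{val}(w)-3$ over the internal vertices $w$. An orientation is an ordering of the vertices together with directions of the edges, up to an even number of transpositions and reversals. Splitting of vertices defines the differential of the hairy graph complex. Let $P_{n,k}$ be its homology in order $n$ and degree $k$. The same construction without hairs gives Kontsevich's odd graph complex $\GC$.
\end{itemize}

\begin{lem}\label{Lknown}
\begin{enumerate}
\item[(1)] \textup{(\cite{LT,T3,AT})} $HH$ is the free graded commutative algebra on $\bigoplus P_{n,k}$, with $P_{n,k}$ placed in $HH_{2n-k,k}$. For $k>n-2$ we have $P_{n,k}=0$, except for $P_{1,0}=\Q x$ and $P_{2,1}=\Q\{x,x\}$.
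\item[(2)] \textup{(\cite{T2,LTV})} The map $HH\to E^2(\Emb)$ is surjective, and its kernel is the ideal generated by $x$ and $\{x,x\}$.
\item[(3)] \textup{(\cite{M1,ST})} $E^r(\K_3)$ degenerates at the $E^2$-page. By \textup{(2)}, so does $E^r(\Emb)$. \qed
\end{enumerate}
\end{lem}
Parts (1) and (2) are often stated for $d\geq 4$, but they concern complexes which depend only on the parity of $d$. We also use the results of two finite computer calculations.
\begin{lem}\label{Ltable}
\begin{enumerate}
\item[(1)] \textup{(\cite{T1,T2}, see also \cite{BW})} $P_{4,2}=P_{5,3}=0$.
\item[(2)] \textup{(\cite{BM}, see also \cite{BW,BHP})} The homology of $\GC$ contains a non-zero class with $6$ loops and $12$ edges. \qed
\end{enumerate}
\end{lem}
The next lemma is a special case of the comparison of hairy and ordinary graph homology in \cite{TW}. We include the short proof.
\begin{lem}\label{Lhair}
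For $g\geq 3$, the homology of $\GC$ with $g$ loops and $2g$ edges injects into $P_{g,g-2}$. In particular, $P_{6,4}\neq 0$.
\end{lem}
\begin{proof}
For a graph $\Gamma$ of $\GC$ and a vertex $w$, let $\Gamma_w$ be $\Gamma$ with a hair attached at $w$. Put $h(\Gamma)=\sum_w\Gamma_w$. This is a chain map, since a graph with the hair in the middle of an edge arises from both ends of the edge, with opposite signs.

On graphs with one hair, define $q(\Gamma_w)=(\operatorname{val}_\Gamma(w)-2)\Gamma$, and let $q$ be zero if the hair is attached to a trivalent vertex. The number $\operatorname{val}-2$ is additive under splitting of a vertex, so $q$ is a chain map. On graphs with $g$ loops, $qh$ is multiplication by $2g-2$. Hence $h$ is injective on homology. If $\Gamma$ has $2g$ edges, it has $g+1$ vertices, so $\Gamma_w$ has order $g$ and degree $g-2$.
\end{proof}

The rest of the paper is devoted to the following theorem.
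\begin{thm}\label{Texcess}
If $z\in H_k(X)$ and $k\geq 2$, then $e(z)\geq 6$.
\end{thm}
\begin{proof}[Proof of Theorems \ref{Tmain1} and \ref{Tmain2} from Theorem \ref{Texcess}]
The map $X\to\Emb(S^1)$ is surjective on homology and comes from a map of presheaves. So for $k\geq 2$, the map $H_k(\Emb(S^1))\to H_k(T_{k+5}\Emb)$ is zero. A Vassiliev class of degree $k$ and order at most $k+2$ comes from the stage $k+4$. This proves Theorem \ref{Tmain2}.

By Lemmas \ref{Lknown} and \ref{Lhair}, we have $E^\infty_{8,4}(\Emb)\supset P_{6,4}\neq 0$. So $\V^4$ contains a non-zero class of order $6$, and Theorem \ref{Tmain2} applies to it.
\end{proof}

\section{The spectral sequence of the framed operad in dimension three}\label{Sspectral}
The following is the case $d=3$ of \cite[Lemma 3.1]{M2}, which is proved there for odd $d\geq 5$. The proof of part (1) is the same as the one given there.
\begin{lem}\label{Lspectral}
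\begin{enumerate}
\item[(1)] There is an isomorphism of algebras $E^2(\fEmb)\cong HH\otimes\Q[\gamma]$, where $\gamma\in E^2_{1,2}$ is the class of $[SO_3]$.
\item[(2)] $d^2\gamma$ is a non-zero multiple of $\{x,x\}$, and $E^3(\fEmb)\cong HH/(\{x,x\})$.
\end{enumerate}
\end{lem}
\begin{proof}
The homology of $\K_3(j)$ lies in even degrees, so $[SO_3]$ acts on it by zero. Hence $H_*(f\K_3^\bullet)$ is the levelwise tensor product of $H_*(\K_3^\bullet)$ and the cobar construction of the coalgebra $H_*(SO_3)$. The homology of the latter is $\Q[\gamma]$. Part (1) follows from the Eilenberg--Zilber theorem.

We prove part (2). Let $C=\prod_jC_*(f\K_3(j))$ be the Hochschild complex of the multiplicative chain operad $C_*(f\K_3)$. Let $D$ be its total differential and $F^aC$ its part of arity at least $a$. The cup product and the Gerstenhaber bracket of $C$ satisfy
\[
F^aC\cdot F^bC\subset F^{a+b}C,\qquad \{F^aC,F^bC\}\subset F^{a+b-1}C,
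\]
and induce the usual operations on the $E^2$-page.

Let $SO_2\subset SO_3$ be the stabilizer of $\mu$, and let $C'\subset C$ be the Hochschild complex of the suboperad $\A\rtimes SO_2$. The $E^2$-page of $C'$ is the cobar homology of $H_*(SO_2)$, which is a polynomial algebra on $[SO_2]$ and lies in total degree $0$. As the filtration is complete, $H_1(C')=0$, and there is a cycle $\rho\in F^1C'$ of degree $0$ whose component $\rho_1$ of arity $1$ represents $[SO_2]$. The cycle $\{\rho,\rho\}$ has degree $1$, so it is a boundary.

Choose a rational $2$-chain $b$ in $SO_3=f\K_3(1)$ such that $\rho'=\rho-Db$ lies in $F^2C$. The component of $\rho'$ of arity $2$ is a $2$-cycle in $f\K_3(2)=S^2\times SO_3\times SO_3$. It is a signed sum of
\[
\rho_2,\qquad \mu\circ_1b,\qquad \mu\circ_2b,\qquad b\circ_1\mu .
\]
Project it to $S^2$. The first three chains go to the point $\mu$. The last one goes to the image of $b$ under $g\mapsto g\mu$. Now $b$ generates $H_2(SO_3,SO_2)$, and this group maps isomorphically to $H_2(S^2,\mu)$. So the leading term of $\rho'$ is $cx$ with $c\neq 0$.

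It follows that $\{\rho',\rho'\}\in F^3C$ has leading term $c^2\{x,x\}$. It is homologous to $\{\rho,\rho\}$, so it is a boundary. Thus $\{x,x\}\in E^2_{3,1}$ is hit by a differential. The only possible source is $E^2_{1,2}=\Q\gamma$.

Finally, $d^2$ is a derivation which vanishes on $HH$. So $d^2(\gamma^iy)=i\gamma^{i-1}(d^2\gamma)y$ for $y\in HH$. By Lemma \ref{Lknown}, $\{x,x\}$ is an exterior generator of $HH$, and the description of $E^3$ follows.
\end{proof}

\begin{lem}\label{Lexcess}
Let $z\in H_k(X)$.
\begin{enumerate}
\item[(1)] $e(z)$ is a non-negative even number or $\infty$.
\item[(2)] If $k\geq 1$, then $e(z)\geq 4$.
\item[(3)] If $k=2$ or $3$, then $e(z)\geq 6$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose $j=v(z)$ is finite. Then $E^3_{j,k}(\fEmb)\neq 0$. By Lemmas \ref{Lknown} and \ref{Lspectral}, this space is spanned by monomials in the generators of $HH$ other than $\{x,x\}$. A factor from $P_{n,l}$ contributes $2(n-l)$ to $j-k$. This contribution is $2$ for $x$, which has degree $0$, and at least $4$ for all the other factors. This proves (1) and (2). If $k\geq 1$ and $j-k=4$, the monomial is a single generator from $P_{k+2,k}$. So (3) follows from Lemma \ref{Ltable}.
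\end{proof}

\section{Generation of the homology by splicing and rotations}\label{Sgeneration}
The torus $S^1\times SO_2$ acts on $X$. The first factor changes the parametrization by $(\theta\cdot K)(t)=K(\theta+t)$, and the second rotates the normal field. The orbits are the Fox--Hatcher and Gramain loops. The fundamental classes of the two circles give operators
\[
B,\ G:H_k(X)\to H_{k+1}(X),\qquad B^2=G^2=BG+GB=0 .
\]

Next we recall splicing, in the form given in \cite{B4}. Let $I_*\subset S^1$ be the complement of $(-1,1)\subset\R$. For $U\in\U$ containing $I_*$, let $\mathrm{Tube}(U)$ be the space of orientation preserving embeddings
\[
(U-\{*\})\times D^2\longrightarrow \R\times D^2
\]
which are the identity outside $[-1,1]\times D^2$. Taking the framed core is a natural weak equivalence $\mathrm{Tube}(U)\to\fEmb(U)$. For $U=S^1$ see \cite{B1}; for other $U$, both sides are equivalent to the space of configurations of $|U|$ framed points in $\R^3$. We use this map to identify $H_*(\mathrm{Tube}(S^1))$ with $H_*(X)$.

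\begin{defi}\label{Dpattern}
A \emph{pattern} of arity $r\geq 0$ consists of disjoint orientation preserving embeddings $c_1,\dots,c_r:[-1,1]\times D^2\to S^3$, called the cylinders, and a framed knot $f:S^1\to S^3$. We require that $f$ misses the sides $c_i([-1,1]\times\partial D^2)$ and that $f(*)$ lies outside the cylinders.

For $J_1,\dots,J_r\in \mathrm{Tube}(S^1)$, we modify $f$ by applying $c_iJ_ic_i^{-1}$ in the $i$-th cylinder, and carry the framing along by the derivative. This gives a map $\mathrm{Tube}(S^1)^r\to X$. We denote this map, and the induced map $H_*(X)^{\otimes r}\to H_*(X)$, by $S_f$.
\end{defi}

We recall the results of Hatcher and Budney \cite{H,B1,B2,B3}. Let $K$ be a framed knot with exterior $C$, and let $X_K$ be its component in $X$. Taking exteriors gives an equivalence $X_K\simeq B\Diff(C\ \mathrm{rel}\ \partial C)$. This space is aspherical, with fundamental group $\Gamma_K=\pi_0\Diff(C\ \mathrm{rel}\ \partial C)$, and it is contractible if $K$ is trivial. The torus action induces the homomorphism $\Z^2\to\Gamma_K$ given by the Dehn twists along a torus parallel to $\partial C$.

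Suppose that $C_1,\dots,C_r\subset C$ are disjoint submanifolds which are exteriors of non-trivial knots $K_1,\dots,K_r$. Then $K=S_f(J_1,\dots,J_r)$ for some pattern $f$ and tubes $J_i$ of type $K_i$, in such a way that $C_i$ is the complement of the tube in the $i$-th cylinder, up to isotopy \cite{B2}. When the $J_i$ vary, the exterior of the splice is the union of a constant piece and of the exteriors of the $J_i$. Therefore the map
\begin{equation}\label{EQglue}
S^1\times SO_2\times\prod_iX_{K_i}\longrightarrow X_K,\qquad (t,J)\mapsto t\cdot S_f(J)
\end{equation}
induces on fundamental groups the homomorphism
\[
\iota:\Z^2\times\prod_i\Gamma_{K_i}\longrightarrow\Gamma_K
\]
given by the boundary twists and by extension by the identity.

Now let $K$ be non-trivial, and let $R$ be the piece of the JSJ decomposition of $C$ which contains $\partial C$. Its complement is a union of exteriors $C_1,\dots,C_r$ of non-trivial knots. The calculation of $X_K$ in \cite{H,B1,B3} says that one of the following holds.
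\begin{enumerate}
\item[(a)] $R$ is hyperbolic, and $\iota$ is injective with image of finite index.
\item[(b)] $R$ is a torus knot exterior or a cable space, and $\iota$ restricts to an isomorphism on $\Z\times\prod_i\Gamma_{K_i}$, where $\Z$ is generated by the meridional twist.
\item[(c)] $K$ is the sum of $r\geq 2$ prime knots, and $R=\Sigma\times S^1$ for a disk $\Sigma$ with $r$ holes. The mapping class group $\mathrm{Mod}(\Sigma,\partial\Sigma)$ is the product of the pure braid group $PB_r$ and $\Z^r$, and it acts on $R$ through the first factor $\Sigma$. The resulting homomorphism $\mathrm{Mod}(\Sigma,\partial\Sigma)\times\prod_i\Gamma_{K_i}\to\Gamma_K$ restricts on $PB_r\times\prod_i\Gamma_{K_i}$ to an injection with image of finite index.
\end{enumerate}

\begin{lem}\label{Lgeneration}
Let $M\subset H_*(X)$ be a graded subspace which contains $H_0(X)$ and is closed under $B$, $G$ and all the operations $S_f$. Then $M=H_*(X)$.
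\end{lem}
\begin{proof}
We show $H_*(X_K)\subset M$ by induction on the maximal number of disjoint, pairwise non-parallel incompressible tori in $C$. The claim is clear for trivial knots. By the inductive hypothesis and the K\"unneth formula, $M$ contains the image in homology of every map (\ref{EQglue}) for which no $\partial C_i$ is parallel to $\partial C$. The inclusion of a subgroup of finite index is surjective on rational homology, so this settles the cases (a) and (b).

In the case (c), $H_*(\Gamma_K)$ is a quotient of $H_*(\mathrm{Mod}(\Sigma,\partial\Sigma)\times\prod_i\Gamma_{K_i})$. The homology of $\mathrm{Mod}(\Sigma,\partial\Sigma)$ is the part of arity $r$ of the homology of the framed little $2$-disks operad, which is generated in arities $1$ and $2$. In other words, it is spanned by the homology of the abelian subgroups $\Lambda$ generated by the Dehn twists along the curves of a pants decomposition of $\Sigma$, boundary curves included.

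Fix such a decomposition. The two inner curves of its outermost pair of pants give two tori in $C$. They bound disjoint exteriors of non-trivial knots $K'$ and $K''$ with $K=K'\# K''$. Every curve of the decomposition, except the outer boundary, gives a twist supported in one of these exteriors, and each $C_i$ lies in one of them. Hence $\Lambda\times\prod_i\Gamma_{K_i}\to\Gamma_K$ factors through
\[
\iota:\Z^2\times\Gamma_{K'}\times\Gamma_{K''}\longrightarrow\Gamma_K .
\]
So its image in homology lies in $M$.
\end{proof}

\section{Estimates of the excess and proof of Theorem \ref{Texcess}}\label{Sproof}
We begin with a description of $v$ which is convenient for geometric operations.
\begin{lem}\label{Lcriterion}
Let $z\in H_k(X)$ and $a\geq 0$.
\begin{enumerate}
\item[(1)] If $v(z)\geq a$, there is a presheaf of chain complexes $N$ with a map $N\to C_*(\fEmb)$, such that $N(U)$ is acyclic for $|U|<a$ and $z$ comes from $H_k(N(S^1))$. The same holds with $\mathrm{Tube}$ in place of $\fEmb$, on the sets $U\supset I_*$.
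\item[(2)] Conversely, suppose that such an $N\to C_*(\fEmb)$ is given only on the subposet $\U^\epsilon_{a-1}\cup\{S^1\}$, for some $\epsilon>0$. Then $v(z)\geq a$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), let $N(U)$ be the homotopy fiber of
\[
C_*(\fEmb(U))\longrightarrow\holim_{V\subset U,\ |V|<a}C_*(\fEmb(V)).
\]
If $|U|<a$, the indexing poset has the largest element $U$, so $N(U)$ is acyclic. For $U=S^1$ the target is $T_{a-1}\fEmb$, so $z$ lifts. For the second statement, take the homotopy pullback of $N$ along $C_*(\mathrm{Tube})\to C_*(\fEmb)$.

In (2), the map from $N(S^1)$ to the target of (\ref{EQsmall}) for $j=a-1$ factors through the homotopy limit of $N$ over $\U^\epsilon_{a-1}$, which is acyclic.
\end{proof}

\begin{lem}\label{Lrotation}
We have $e(Gz)\geq e(z)$ and $e(Bz)\geq e(z)-2$.
\end{lem}
\begin{proof}
Let $a\leq v(z)$ be finite, and take $N$ as in Lemma \ref{Lcriterion}. The group $SO_2$ acts on the whole presheaf $\fEmb$. So the presheaf $C_*(SO_2)\otimes N$ shows that $v(Gz)\geq a$. This gives $e(Gz)\geq e(z)-1$, and the first inequality follows because the excess is even.

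For the second one we must show $v(Bz)\geq a-1$, and we may assume $a\geq 2$. Take $\epsilon<1/(2a)$, and subdivide $S^1$ into closed arcs $I_1,\dots,I_q$ of length less than $\epsilon$. Let $A$ be one of these arcs or one of their end points. For $U\in\U^\epsilon_{a-2}\cup\{S^1\}$, let $U_A$ be the union of $U+A$ and the open $\epsilon$-neighborhood of $*$. Reparametrization gives maps
\[
A\times\fEmb(U_A)\longrightarrow\fEmb(U),\qquad(\theta,K)\mapsto K(\theta+\cdot\,),
\]
which are natural in $U$ and compatible with passing from an arc to its end points. Define $N'(U)$ as the double mapping cylinder of
\[
\bigoplus_iC_*(I_i)\otimes N(U_{I_i})\longleftarrow\bigoplus_i\bigoplus_{p\in\partial I_i}N(U_{I_i})\longrightarrow\bigoplus_pN(U_p).
\]
The above maps give a natural map $N'(U)\to C_*(\fEmb(U))$.

The complex $N'(S^1)$ is the tensor product of a chain model of $S^1$ with $N(S^1)$, and its map to $C_*(X)$ is induced by the circle action. So $Bz$ comes from $N'(S^1)$. If $U\neq S^1$, then $U$ has at most $a-1$ components. Hence $U_A$ has at most $a$ components and length less than $1$, so $|U_A|<a$. Thus $N'(U)$ is acyclic, and Lemma \ref{Lcriterion} applies.
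\end{proof}

\begin{lem}\label{Lsplice}
\begin{enumerate}
\item[(1)] For any pattern $f$, we have $e(S_f(z_1,\dots,z_r))\geq\sum_ie(z_i)$.
\item[(2)] Let $f$ and $f'$ be patterns of arity $1$ with the same cylinder. Suppose that they agree, with their framings, outside a closed arc $\beta\subset S^1-\{*\}$, and that $f(\beta)$ and $f'(\beta)$ miss the cylinder. Then $e(S_fz-S_{f'}z)\geq e(z)+2$.
\end{enumerate}
\end{lem}
\begin{proof}
We prove (1). Let $a_i\leq v(z_i)$ be finite, put $a=\sum a_i$, and take $N_i\to C_*(\mathrm{Tube})$ for $(z_i,a_i)$ as in Lemma \ref{Lcriterion}. Choose $\epsilon$ so small that the image under $f$ of an arc of length less than $\epsilon$ meets at most one cylinder, and meets none if the arc contains $*$.

Let $U\in\U^\epsilon_{a-1}$. For each component $\alpha$ of $U$ such that $f(\alpha)$ meets the $i$-th cylinder, take the convex hull of the projection of $c_i^{-1}(f(\alpha))$ to $[-1,1]$. Let $U_i\subset S^1$ be the open $\epsilon$-neighborhood of the union of $I_*$ and these intervals. For $U=S^1$ put $U_i=S^1$. The assignment $U\mapsto U_i$ preserves inclusions. The restriction of $S_f(J_1,\dots,J_r)$ to $U$ involves only the restrictions of the $J_i$ to $U_i$, so splicing defines natural maps
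\[
\prod_i\mathrm{Tube}(U_i)\longrightarrow\fEmb(U),\qquad N(U):=\bigotimes_iN_i(U_i)\longrightarrow C_*(\fEmb(U)).
\]
The class $S_f(z_1,\dots,z_r)$ comes from $N(S^1)$.

Let $U\neq S^1$. There are fewer than $a$ of the above intervals, and their lengths tend uniformly to $0$ with $\epsilon$. So for small $\epsilon$ we have $U_i\neq S^1$ and
\[
\sum_i|U_i|\leq|U|<a .
\]
Hence $|U_i|<a_i$ for some $i$, and $N(U)$ is acyclic. By Lemma \ref{Lcriterion}, $v(S_f(z_1,\dots,z_r))\geq a$. Since degrees add, (1) follows.

We prove (2). Let $a\leq v(z)$ be finite, and take $N_1\to C_*(\mathrm{Tube})$ for $(z,a)$. Choose $\epsilon$ as above, and so small that an arc of length less than $\epsilon$ which meets $\beta$ does not contain $*$ and is mapped outside the cylinder. For $U\in\U^\epsilon_a\cup\{S^1\}$, the set $U_1$ is then the same for $f$ and for $f'$. Put
\[
N(U)=\begin{cases}N_1(U_1)&\text{if }U\cap\beta\neq\emptyset,\\ 0&\text{otherwise.}\end{cases}
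\]
The two splicing maps $\mathrm{Tube}(U_1)\to\fEmb(U)$ are equal if $U$ misses $\beta$. So their difference on chains gives a natural map $N(U)\to C_*(\fEmb(U))$, and $S_fz-S_{f'}z$ comes from $N(S^1)$.

If $U\neq S^1$ meets $\beta$, one of the components counted in $|U|$ does not contribute to $U_1$. Then $|U_1|<a$ and $N(U)$ is acyclic. Hence $v(S_fz-S_{f'}z)\geq a+1$. This gives $e(S_fz-S_{f'}z)\geq e(z)+1$, and (2) follows because the excess is even.
\end{proof}

\begin{lem}\label{Lcable}
For any pattern $f$ of arity $1$, there are a pattern $f_0$ of arity $1$ and an integer $l$ such that for all homogeneous $z\in H_*(X)$,
\[
e(S_fz-S_{f_0}z)\geq e(z)+2,\qquad BS_{f_0}z=S_{f_0}(lBz+Gz).
\]
\end{lem}
\begin{proof}
An isotopy of a pattern changes $S_f$ by a homotopy. So we may assume that the cylinder is the standard one $[-1,1]\times D^2\subset\R^3$. The complement $V$ of its side in $S^3$ is an open solid torus with core $S^1$. Let $l\in\pi_1(V)=\Z$ be the class of $f$.

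Let $W\cong S^1\times D^2$ be a thin round tubular neighborhood of $S^1$ in $V$. The torus $S^1\times SO_2\subset SO_4$ acts on $W$ by rotating the two factors. Let $\lambda(\theta)=(l\theta,\theta)$, where we identify $SO_2$ with $S^1$. Take a point $w\in W$ near $*$ and off the core, and put $f_0(\theta)=\lambda(\theta)w$. This is an embedded circle, and we frame it by a $\lambda$-invariant normal field.

The knots $f$ and $f_0$ are homotopic in $V$. After an isotopy of $f$ they agree near $*$, and are homotopic relative to a neighborhood of $*$. So they are related by isotopies of patterns and by finitely many crossing changes and changes of framing. By an isotopy of $V$, each change can be made to take place in a small ball which misses the cylinder and $f(*)$. The inequality now follows from Lemma \ref{Lsplice} (2).

Let $X'$ be the space of orientation preserving embeddings $W\to S^3$ modulo $SO_4$. Extending a tube by the identity to $V$ and restricting it to $W$, we factor the equivalence $\mathrm{Tube}(S^1)\to X$ through $X'$. The map $X'\to X$ which takes the framed core is an equivalence. Under it, the action of the torus on $X'$ by precomposition induces the operators $B$ and $G$. On $X'$, the map $S_{f_0}$ is given by $\phi\mapsto\phi\circ f_0$, and
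\[
(\phi\circ f_0)(\theta+t)=(\phi\circ\lambda(\theta))(f_0(t)).
\]
So $S_{f_0}$ carries the action of the circle $\lambda$ to reparametrization. This circle induces the operator $lB+G$, which proves the equality.
\end{proof}

A lower bound for the excess alone is not preserved by $B$. We therefore carry a stronger condition through the induction.
\begin{defi}
A homogeneous class $z\in H_*(X)$ is \emph{deep} if $e(z)\geq 6$ and $e(Bz)\geq 6$.
\end{defi}
The deep classes of a given degree form a vector subspace. By Lemma \ref{Lrotation}, every class of excess at least $8$ is deep.

\begin{proof}[Proof of Theorem \ref{Texcess}]
Let $M\subset H_*(X)$ be the sum of $H_0(X)$, $H_1(X)$ and the spaces of deep classes of degree at least $2$. By Lemma \ref{Lgeneration}, it is enough to show that $M$ is closed under $B$, $G$ and splicing. By Lemma \ref{Lexcess} (3), every class of degree $2$ is deep.

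We first consider $B$ and $G$. They send classes of degree at most $1$ into $M$, by the last remark. Let $z$ be deep. Then $Bz$ is deep since $B^2z=0$. Also $Gz$ is deep, since Lemma \ref{Lrotation} gives
\[
e(Gz)\geq e(z)\geq 6,\qquad e(BGz)=e(GBz)\geq e(Bz)\geq 6 .
\]

Next let $y=S_f(z_1,\dots,z_r)$ with homogeneous $z_i\in M$. We may assume that $y$ has degree at least $2$. If two or more of the $z_i$ have positive degree, then $e(y)\geq 8$ by Lemma \ref{Lexcess} and Lemma \ref{Lsplice} (1). So $y$ is deep.

Otherwise exactly one of the $z_i$, say $z$, has positive degree. It has the same degree as $y$, so it is deep. By linearity we may assume that the other $z_i$ are classes of points. Substituting these points into their cylinders, we may assume that $f$ has arity $1$ and $y=S_fz$. Take $f_0$ and $l$ as in Lemma \ref{Lcable}. The class $y-S_{f_0}z$ has excess at least $8$, so it is deep. By Lemmas \ref{Lrotation}, \ref{Lsplice} and \ref{Lcable},
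\[
e(S_{f_0}z)\geq e(z)\geq 6,\qquad e(BS_{f_0}z)\geq e(lBz+Gz)\geq 6 .
\]
So $S_{f_0}z$ is deep, and hence so is $y$. Thus $M=H_*(X)$.
\end{proof}

\begin{rem}
By Theorem \ref{Tmain2} and Lemma \ref{Lknown}, the kernel of (\ref{EQev}) contains a subspace dual to $P_{k+2,k}$ for every $k\geq 2$. By Lemma \ref{Lhair}, each non-zero homology class of $\GC$ with $g\geq 4$ loops and $2g$ edges therefore gives a counterexample of degree $g-2$ and order $g$. We do not know whether there are infinitely many such classes, nor whether (\ref{EQev}) is injective for $k=1,2,3$.
\end{rem}

\end{document}
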